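# Ergodic actions of compact Lie groups and the classification of compact quantum groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the compact quantum groups that have the same fusion rules and dimensions of representations as a simply connected simple compact Lie group $G$. This rests on two results of independent interest. First, no semisimple compact Lie group acts ergodically on a $\mathrm{II}_1$ factor. This settles a problem of Høegh-Krohn, Landstad and Størmer from 1981, and it leads to a classification of all ergodic actions of all compact Lie groups. Second, every rigid C\*-tensor category with the fusion rules of $G$ is a twist of $\operatorname{Rep}G_q$. No braiding is assumed.

## 1. Introduction

Wang's theory of normal quantum subgroups [W1] serves a larger programme: a Killing–Cartan classification of simple compact quantum groups [W2, W3]. The basic case of this programme was posed by Woronowicz [Wo] for $SU(n)$.

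Throughout, $G$ is a simply connected simple compact Lie group with weight lattice $P$ and root lattice $Q$. A compact quantum group is *of $G$-type* if its representation semiring is isomorphic to that of $G$ by a dimension-preserving isomorphism. The problem is to classify these quantum groups.

### Previous results

Let $G_q$, $q>0$, be the Drinfeld–Jimbo deformation. Let $c:P\times P\to\mathbb T$ be a cochain whose coboundary $\partial c$ descends to $P/Q$. Conjugating the dual coproduct of $G_q$ by $c$ gives a quantum group $G_q^c$ of $G$-type. Its representation category is $\operatorname{Rep}G_q$ with associator twisted by $\partial c$ [NY1].

Neshveyev and Yamashita [NY1, NY2] classified the quantum groups of $G$-type that have such a representation category with $q\ne1$. In [NY2] they single out two main remaining questions.

**Are there other categories with the fusion rules of $G$?** For $SU(n)$ there are none, by Kazhdan–Wenzl [KW] and Jordans [J]. For orthogonal and symplectic groups [TW] and for $G_2$ [MW] there are results that assume a braiding.

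**What happens at $q=1$?** This requires a classification of unitary fiber functors on the representation category of a compact group, or equivalently of its ergodic actions of full multiplicity. The obstacle is the problem raised in [HLS] (see also [W4]): can a semisimple compact Lie group act ergodically on the hyperfinite $\mathrm{II}_1$ factor $R$?

Ergodic actions were classified for abelian groups in [OPT]. Wassermann classified them for $SU(2)$, where the answer is no [Wa3], and classified those of full multiplicity for $SU(3)$ [Wa4]. Gelaki [Ge] recently classified algebraic fiber functors for groups whose identity component is a torus. Whether every Hopf 2-cocycle of a reductive group is supported on such a subgroup is a question of Etingof and Gelaki [Ge, Question 1.1]. Woronowicz's problem had been solved completely only for $SU(2)$ and $SU(3)$; see [Oh, NY2].

### New results

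We answer both questions.

**Theorem A.** *Let a compact group $K$ act ergodically on a factor $M$. Let $N$ be a closed normal subgroup such that $K/N$ is a Lie group with semisimple Lie algebra. Then $M^N$ is finite dimensional. In particular, no semisimple compact Lie group acts ergodically on an infinite-dimensional factor.*

Now let $K$ be any compact Lie group. A *datum over $K$* is a triple $(L,\theta,\pi)$ with the following properties.

- $\theta:L\to H$ is a covering homomorphism of Lie groups onto a closed subgroup $H\subset K$. Its kernel $\Lambda$ is isomorphic to $\mathbb Z^k$ for some $k\ge0$, and the identity component $L^0$ is compact.
- $\pi$ is an irreducible projective unitary representation of $L$.
- If $1\neq\lambda\in\Lambda$, then the operator $\pi(\lambda)$ lies neither in $\pi(\Lambda)'$ nor in $\pi(L^0)'$.

Data are considered up to isomorphism of $L$, conjugation of $\theta$ in $K$, and projective unitary equivalence of $\pi$. The group $H=L/\Lambda$ acts on $\pi(\Lambda)'$ by $\operatorname{Ad}\pi$.

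The map $\theta$ identifies $L^0$ with $H^0$, and commutators embed $\Lambda$ in $\operatorname{Hom}(H^0,\mathbb T)$. We will see that $\pi|_\Lambda$ is a sum of a finite number $n$ of copies of a twisted regular representation. Call the datum *nondegenerate* if $H^0$ is a torus and
$$n^2=[H:H^0]\,[\widehat{H^0}:\Lambda].$$
For finite $L$ this says that $(\dim\pi)^2=|L|$.

**Theorem B.** *Let $K$ be a compact Lie group.*

1. *The map $(L,\theta,\pi)\mapsto\operatorname{Ind}_H^K\pi(\Lambda)'$ is a bijection from classes of data onto isomorphism classes of ergodic actions of $K$ on von Neumann algebras.*
2. *The action has full multiplicity if and only if the datum is nondegenerate. Thus nondegenerate data parametrize the classes of unitary dual 2-cocycles on $K$, and each class is induced from a subgroup whose identity component is a torus.*
3. *$K$ acts ergodically on $R$ if and only if its Lie algebra carries a nonzero $\operatorname{Ad}K$-invariant alternating bilinear form.*

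Part 2 answers the unitary case of the question of Etingof and Gelaki.

**Theorem C.** *Every rigid C\*-tensor category with the fusion rules of $G$ is unitarily monoidally equivalent to $\operatorname{Rep}G_q^c$ for some $q>0$ and some $c$. The equivalence preserves the labelling of simple objects by dominant weights.*

Put $e=2$ if $G$ has type $D_{2m}$, and $e=1$ otherwise. Fix a surjection $\mathbb Z^e\to P/Q$. Dually it embeds $Z(G)$ in $\mathbb T^e$. Put
$$\tilde G=(G\times\mathbb T^e)/\{(z,z^{-1}):z\in Z(G)\}.$$
For $SU(n)$ the natural choice gives $U(n)$. Call a nondegenerate datum over $\tilde G$ *admissible* if for every character $\chi$ of $\tilde G$ there is $l_\chi\in L$ with $\theta(l_\chi)\in Z(\tilde G)$ and
$$\pi(l)\pi(l_\chi)\pi(l)^*=\chi(\theta(l))\,\pi(l_\chi)\qquad(l\in L).$$

**Theorem D.** *The compact quantum groups of $G$-type are the following.*

1. *Those not of Kac type are the $G_q^c$ with $q\ne1$.*
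2. *Those of Kac type arise by twisting $\tilde G$ by the cocycle of an admissible datum and then setting all group-like elements of the function algebra equal to $1$. Two admissible data give isomorphic quantum groups if and only if their cocycle classes lie in one orbit of*
$$\operatorname{Aut}^\otimes(\operatorname{Rep}\tilde G)\cong H^2(\mathbb Z^e;\mathbb T)\rtimes\operatorname{Out}(\tilde G).$$

*All of them are simple and have property $F$ in Wang's sense.*

The isomorphisms in case 1 are determined in [NY1, NY2]. In case 2 with $e=1$, the condition says that the data agree up to an automorphism of $\tilde G$.

Theorems B and D classify in terms of subgroups and projective representations. We do not list the finite subgroups that occur, which is not feasible in large rank [NY1].

### Methods

Theorem A compares two estimates for the mixing of equivariant inner completely positive maps. One of them uses the multiplicity argument of Sarnak and Xue [SX] and an induction on scales, as in work on random walks on compact groups [V].

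For Theorem C we build a fiber functor from the spaces $\operatorname{Hom}(V_{\lambda+\mu},X\otimes V_\lambda)$ as $\lambda\to\infty$, an idea that goes back to Kazhdan and Lusztig [KL]. A monotonicity formula for the categorical trace makes this work without a braiding. Section 4 is independent of Sections 2 and 3.

## 2. Proof of Theorem A

Actions are continuous, and *ergodic* means $M^K=\mathbb C$. By [HLS], the invariant state $\tau$ of an ergodic action $\alpha$ is a trace, and the isotypic subspaces satisfy
$$\dim M_\sigma\le(\dim\sigma)^2\qquad(\sigma\in\operatorname{Irr}K).\tag{2.1}$$
The *core* $\bigoplus_\sigma M_\sigma$ is a weakly dense $*$-subalgebra.

A *channel of rank at most $r$* is a map $\Phi(x)=\sum_{i=1}^rb_ixb_i^*$, where $b_i\in M$ and $\sum b_ib_i^*=\sum b_i^*b_i=1$. It is a contraction on $L^2(M)$. We write $\|\cdot\|_{HS}$ for the Hilbert–Schmidt norm of operators on $L^2(M)$.

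**Lemma 2.1.** *Let $T,T':M\to M$ be completely positive maps that extend to Hilbert–Schmidt operators.*

*(a) If $T'-T$ is completely positive, then $\|T\|_{HS}\le\|T'\|_{HS}$.*

*(b) If $\Phi$ is a channel of rank at most $r$, then $\|T\|_{HS}^2\le r\|\Phi T\|_{HS}^2$.*

*Proof.* Let $\mathcal M=M\bar\otimes M^{\rm op}$, with trace $\tilde\tau$. Let $(e_j)$ be an orthonormal basis of $L^2(M)$. The kernel $k_T=\sum_jTe_j\otimes(e_j^*)^{\rm op}\in L^2(\mathcal M)$ satisfies
$$\|k_T\|_2=\|T\|_{HS},\qquad\tilde\tau(k_T(x\otimes y^{\rm op}))=\tau(T(y)x).$$
For a finite sum $\xi=\sum_ix_i\otimes y_i^{\rm op}$, complete positivity gives
$$\tilde\tau(k_T\xi\xi^*)=\sum_{i,j}\tau\big(x_i^*T(y_i^*y_j)x_j\big)\ge0.$$
By Kaplansky's density theorem, $k_T$ lies in the self-dual cone $L^2(\mathcal M)_+$. Part (a) follows from $\langle k_{T'}-k_T,k_{T'}+k_T\rangle\ge0$.

For (b), write $b_i$ for $b_i\otimes1$, so that $k_{\Phi T}=\sum b_ik_Tb_i^*$. For $k\in\mathcal M_+$ we have
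$$\|k\|_2\le\sum_i\|k^{1/2}b_i^*b_ik^{1/2}\|_2=\sum_i\|b_ikb_i^*\|_2\le\sqrt r\,\Big\|\sum_ib_ikb_i^*\Big\|_2 .$$
The last step uses Cauchy–Schwarz and the fact that positive elements have nonnegative inner products. By continuity the inequality holds for $k=k_T$. ∎

Put $\bar K=K/N$ and $d=\dim\bar K$. By (2.1) we may assume $d>0$. Give $\bar K$ the metric defined by minus the Killing form. The Laplacian acts on each $\sigma\in\operatorname{Irr}\bar K$ by a scalar $c_\sigma\ge0$. Let $p_s$ be the heat kernel of $\bar K^0$. We use three standard facts.

- The heat trace $\sum_\sigma(\dim\sigma)^2e^{-sc_\sigma}$ is finite for $s>0$.
- There is $\kappa>0$ with $\dim\sigma\ge\kappa c_\sigma^{1/2}$ for all $\sigma$. Indeed, root strings show that a representation of $\bar K^0$ with highest weight $\lambda$ has dimension at least $1+\max_i\langle\lambda,\alpha_i^\vee\rangle$. This is where semisimplicity matters.
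- For $t\le s$ we have $p_t\le(s/t)^{d/2}p_s$ pointwise. This is the Li–Yau inequality [LY] in nonnegative Ricci curvature.

Let $E_N:M\to M^N$ be the averaging map, and put
$$T_s=\int_{\bar K^0}p_s(g)\,\alpha_gE_N\,dg.$$
This map acts as $e^{-sc_\sigma}$ on $M_\sigma$ for $\sigma\in\operatorname{Irr}\bar K$, and as zero on the other isotypic subspaces. It is completely positive and Hilbert–Schmidt.

Let $\Phi$ be a $K$-equivariant channel. It commutes with $T_s$. The Li–Yau inequality and Lemma 2.1(a) give
$$\|\Phi T_t\|_{HS}\le(s/t)^{d/2}\|\Phi T_s\|_{HS}\qquad(t\le s).\tag{2.2}$$
Let $\Pi$ be the projection onto $\mathbb C1$. Say that $\Phi$ *mixes at scale $s$* if $\|\Phi T_s-\Pi\|_{HS}\le1/20$. In that case $\|\Phi T_s\|_{HS}\le2$. Put $\varepsilon=1/(8d)$.

**Lemma 2.2.** *There is $s_0\in(0,1)$, depending only on $\bar K$, with the following property. If an equivariant channel $\Phi$ mixes at a scale $s\le s_0$, then $\Phi^2$ mixes at scale $s^{1+\varepsilon}$.*

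*Proof.* Put $t=s^{1+\varepsilon}/2$ and $A=\Phi T_t-\Pi$. Then $A^2=\Phi^2T_{2t}-\Pi$. Write $A=A_0\oplus A_1$, where $A_0$ is the part with $c_\sigma\le1/s$ and $A_1$ is the part with $c_\sigma>1/s$.

The hypothesis gives $\|A_0\|_{HS}\le\mathrm e/20$. Hence $\|A_0^2\|_{HS}\le\mathrm e^2/400<1/40$.

By (2.2), $\|A_1\|_{HS}\le2(s/t)^{d/2}$. The operator $A_1^*A_1$ commutes with $K$, so each of its nonzero eigenvalues has multiplicity at least $\kappa s^{-1/2}$. Therefore $\|A_1\|\le\kappa^{-1/2}s^{1/4}\|A_1\|_{HS}$, and
$$\|A_1^2\|_{HS}\le4\kappa^{-1/2}s^{1/4}(s/t)^d=2^{d+2}\kappa^{-1/2}s^{1/8}.$$
Choose $s_0$ so that this is at most $1/40$. ∎

*Proof of Theorem A.* **Step 1: a channel that mixes at scale $s_0$.** Choose a finite set $\Sigma\subset\operatorname{Irr}\bar K$ with
$$\sum_{\sigma\notin\Sigma}(\dim\sigma)^2e^{-2s_0c_\sigma}<1/800.$$
Put $X=\bigoplus_{\sigma\in\Sigma\setminus\{1\}}M_\sigma$. Since $M$ is a factor, no nonzero element of $X$ commutes with the whole core. As $\dim X<\infty$, there is a finite-dimensional, invariant, self-adjoint subspace $W\ni1$ of the core with $W'\cap X=0$.

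Let $a_1=1,a_2,\dots,a_w$ be a self-adjoint orthonormal basis of $W$. The tensor $\sum a_i\otimes a_i$ is invariant, so $\sum a_i^2=w$ by ergodicity. Hence
$$\Phi(x)=\frac1w\sum_ia_ixa_i$$
is an equivariant channel. It is self-adjoint on $L^2(M)$, and
$$\langle(1\mp\Phi)x,x\rangle=\frac1{2w}\sum_i\|a_ix\mp xa_i\|_2^2 .$$
It follows that $\|\Phi|_X\|<1$. So some power $\Phi^m$ mixes at scale $s_0$.

**Step 2: the rank of $\Phi^l$ is at most $(l+1)^{w^2}$.** Let $W^l$ be the span of the products of $l$ elements of $W$. Express $\Phi^l$ in a basis of $W^l$ and diagonalize the positive matrix of coefficients. This shows that the rank is at most $\dim W^l$.

As a representation, $W^l$ is a quotient of $W^{\otimes l}$. By (2.1), its dimension is at most that of the space of matrix coefficients of $W^{\otimes l}$. That space is spanned by the monomials of degree $l$ in $w^2$ commuting functions on $K$.

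**Step 3: comparison.** Put $s_j=s_0^{(1+\varepsilon)^j}$. By Lemma 2.2, $\Phi^{2^jm}$ mixes at scale $s_j$. Lemma 2.1(b) and Step 2 give a constant $C$ with
$$\|T_{s_j}\|_{HS}^2\le4(2^jm+1)^{w^2}\le C^j\qquad(j\ge1).$$
Suppose that $\sigma$ occurs in $M^N$ and $1/s_{j-1}<c_\sigma\le1/s_j$. Then
$$\kappa\,s_{j-1}^{-1/2}\le\dim\sigma\le\mathrm e^2\|T_{s_j}\|_{HS}^2\le\mathrm e^2C^j .$$
The left side grows doubly exponentially in $j$, so $j$ is bounded. Thus only finitely many $\sigma$ occur in $M^N$, and (2.1) finishes the proof. ∎

## 3. Proof of Theorem B

The centre of an ergodic $K$-algebra is $L^\infty(K/H)$ for a closed subgroup $H$. By imprimitivity, the algebra is induced from an ergodic action of $H$ on a factor [Wa1]. The subgroup and its action are the stabilizer and the fibre at a point of $K/H$, so they are unique up to conjugation.

For part 1 it therefore suffices to match ergodic actions $\alpha$ of $H$ on factors $M$ with data satisfying $\theta(L)=H$. Let $Z$ be the identity component of the centre of $H^0$. By Theorem A, $M^Z$ is finite dimensional.

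**Lemma 3.1.** *There is a decomposition $M=A\otimes B$ into $H^0$-invariant subfactors such that $A\cong M_n(\mathbb C)$ and $B^Z=\mathbb C$.*

*Proof.* The minimal central projections $z_1,\dots,z_r$ of $M^Z$ are fixed by $H^0$. Choose minimal projections $f_j\le z_j$ of $M^Z$. Since $M$ is a factor, $f_jMf_1$ contains a nonzero $Z$-eigenvector $y_j$, with character $\chi_j$ say. Take $y_1=f_1$. By minimality we can normalize so that $y_j^*y_j=f_1$ and $y_jy_j^*=f_j$. Then $M^Z$ and the $y_j$ generate a unital matrix subalgebra $A$.

Any $\chi_j$-eigenvector $x\in f_jMf_1$ equals $y_j(y_j^*x)$, which lies in $\mathbb Cy_j$. So $M^Zy_jM^Z$ spans the whole $\chi_j$-eigenspace of $z_jMz_1$. That eigenspace is $H^0$-invariant, and hence so is $A$. Put $B=A'\cap M$. Then $B^Z\subset A\cap B=\mathbb C$. ∎

Consequently $B$ is the closed span of unitary eigenvectors $b_\chi$, unique up to scalars. Here $\chi$ runs through a subgroup $\Lambda\subset\hat Z$.

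A *frame* for $M$ is a normal unital representation $\varrho$ of $M$, together with a unitary representation $u$ of $Z$ implementing $\alpha|_Z$, such that $\varrho(M)$ and $u(Z)$ are jointly irreducible.

**Lemma 3.2.** *A frame exists. It is unique up to unitary equivalence and multiplication of $u$ by a character.*

*Proof.* Represent $M=A\otimes B$ on $\mathcal H=\mathbb C^n\otimes L^2(B)$. On this space $\alpha|_{H^0}$ is implemented by a continuous projective representation $\sigma$. Projective representations of tori lift to representations, so $\sigma|_Z$ lifts to some $u$. The commutant $M'$ consists of the right multiplications by $B$, and its $Z$-fixed part is $\mathbb C$. So this is a frame.

Now take any frame. Choose a unit eigenvector $\xi$ of $u$ in the range of $\varrho(f_1)$, and multiply $u$ by a character so that it fixes $\xi$. By irreducibility, $\xi$ is cyclic for $\varrho(M)$. Its vector state is $Z$-invariant and supported under $f_1$, so it equals $x\mapsto\tau(f_1x)/\tau(f_1)$. This state determines the frame. ∎

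**From actions to data.** Fix a frame on a Hilbert space $\mathcal H$ and define
$$L_M=\big\{(h,[v])\in H\times PU(\mathcal H):\ \operatorname{Ad}v|_M=\alpha_h,\ \ vu_zv^*\in\mathbb Tu_{hzh^{-1}}\text{ for all }z\in Z\big\}.$$
Let $\theta$ and $\pi$ be the two projections. By Lemma 3.2 this triple depends only on the action, up to equivalence. We use the frame constructed in the proof of that lemma.

For $h\in H$, the pair $(\alpha_h,\ z\mapsto u_{hzh^{-1}})$ is another frame. So $\theta$ is onto, by Lemma 3.2.

The kernel of $\theta$ consists of the classes of unitary $Z$-eigenvectors in $M'$, that is, of the right multiplications by the $b_\chi$. It is a discrete group isomorphic to $\Lambda$. It acts on $\mathcal H$ by $n$ copies of a twisted regular representation.

The map $h\mapsto(h,\sigma(h))$ is a continuous section over $H^0$. Hence $L_M$ is a Lie group covering $H$, with $L_M^0\cong H^0$. We have $\pi(\Lambda)'=M$, and so $\pi(L_M)'=M^H=\mathbb C$. The last condition in the definition of a datum holds because $B$ is a factor and $B^Z=\mathbb C$. Thus $M$ comes from a datum.

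**From data to actions.** Let $(L,\theta,\pi)$ be a datum with $\theta(L)=H$. Put $M=\pi(\Lambda)'$. Then $M^H=\pi(L)'=\mathbb C$.

Lift $\pi|_Z$ to a representation $u$. The discrete normal subgroup $\Lambda$ commutes with $L^0$, and characters of $L^0$ are determined by their restrictions to $Z$. So the $\pi(\lambda)$ are eigenvectors of $\operatorname{Ad}u$ with distinct characters. It follows that every $Z$-eigenvector in $\pi(\Lambda)''$ is a multiple of some $\pi(\lambda)$.

The centre of $\pi(\Lambda)''$ is spanned by eigenvectors, and is therefore trivial. Thus $M$ is a factor, and $(\mathrm{id},u)$ is a frame. The continuous homomorphism $l\mapsto(\theta(l),\pi(l))$ from $L$ to $L_M$ covers the identity of $H$ and is bijective on kernels. So it is an isomorphism. This proves part 1.

**Full multiplicity.** An action has full multiplicity if equality holds in (2.1) for every $\sigma$. Such actions correspond bijectively to classes of unitary dual 2-cocycles, compatibly with induction [Wa2, La, BDV].

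By Frobenius reciprocity and (2.1), $\operatorname{Ind}_H^KM$ has full multiplicity if and only if $M$ does. The group $[H^0,H^0]$ acts trivially on $B$, since it preserves each line $\mathbb Cb_\chi$. So only finitely many of its irreducible representations occur in $M$. Full multiplicity therefore forces $H^0=Z$.

Suppose that $H^0=Z$. By (2.1), each $Z$-eigenspace $M_\chi$ has dimension at most $[H:Z]$. Full multiplicity means equality for all $\chi$. By Lemma 3.1, $\dim M_\chi$ depends only on $\chi$ modulo $\Lambda$, and its sum over $\hat Z/\Lambda$ is $n^2$. This proves part 2.

**Actions on $R$.** Put $\Gamma=K/K^0$. If $K$ acts ergodically on $R$, then $H=K$ and $\Lambda\neq0$. The commutator bicharacter on $\Lambda$ is $\Gamma$-invariant and nondegenerate, so it has infinite order. Write it as $e^{i\beta}$ with $\beta$ real and alternating. Then $\sum_{\gamma\in\Gamma}\gamma\beta$ is a nonzero invariant form on $\Lambda\otimes\mathbb R$. This space is a direct summand of the representation $\mathfrak k^*\cong\mathfrak k$.

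Conversely, an invariant alternating form on $\mathfrak k$ has $[\mathfrak k,\mathfrak k]$ in its radical. Passing to a quotient, we may assume that $K^0$ is a torus $T$. Dividing by its $|\Gamma|$-torsion subgroup, we may assume that $K=T\rtimes\Gamma$, because $|\Gamma|$ annihilates $H^2(\Gamma;T)$. There is then an invariant integral alternating form $\beta$ that is nondegenerate on a nonzero invariant sublattice of $\hat T$. The von Neumann algebra of this lattice twisted by $e^{i\beta}$ is $R$, and $T\rtimes\Gamma$ acts ergodically on it. ∎

## 4. Proof of Theorem C

We use the conventions of [NT1] for C\*-tensor categories. Let $\mathcal C$ be strict, with simple objects $V_\lambda$ indexed by the dominant weights $\lambda\in P_+$.

Write $\alpha_i$ for the simple roots and $\varpi_i$ for the fundamental weights. Put $\rho=\sum\varpi_i$ and $\lambda(i)=\langle\lambda,\alpha_i^\vee\rangle$. Short roots have squared length $2$. The notation $\lambda\to\infty$ means that every $\lambda(i)\to\infty$.

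For an object $X$, let $m_X(\mu)$ be the multiplicity of the weight $\mu$ in the corresponding representation of $G$. By the classical fusion rules, the Hilbert space
$$H_\lambda(X,\mu)=\operatorname{Hom}(V_{\lambda+\mu},X\otimes V_\lambda)$$
has dimension at most $m_X(\mu)$, with equality for large $\lambda$. Fix isometries $v_{\lambda,\kappa}:V_{\lambda+\kappa}\to V_\lambda\otimes V_\kappa$. They are unique up to phase.

Let $\operatorname{Tr}$ be the standard categorical trace, and put $d_X=\operatorname{Tr}1_X$ and $d_\lambda=d_{V_\lambda}$. If $V_\eta\subset X\otimes V_\lambda$, then $V_\lambda\subset\bar X\otimes V_\eta$, and so $d_\eta\ge d_\lambda/d_X$.

### 4.1. A monotonicity formula

Fix $X$ and $\nu\in P_+$. Call $(\mu,\nu)$ the *degree* of a weight $\mu$. Let $e_\lambda^a\in\operatorname{End}(X\otimes V_\lambda)$ be the projection onto the sum of the summands $V_{\lambda+\mu}$ with $\mu$ of degree $a$. The index $a$ runs through a finite set independent of $\lambda$. Put
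$$D(\lambda)=d_\lambda^{-1}\sum_aa\operatorname{Tr}e_\lambda^a .$$

**Lemma 4.1.** *There is $C=C(X,\nu)>0$ such that, for all $\lambda,\kappa\in P_+$ and all $a$,*
$$\big\|(e^a_\lambda\otimes1)(1\otimes v_{\lambda,\kappa})-(1\otimes v_{\lambda,\kappa})e^a_{\lambda+\kappa}\big\|^2\le C\big(D(\lambda)-D(\lambda+\kappa)\big).$$
*Moreover, $d_{\lambda+\kappa+\mu}/d_{\lambda+\kappa}\le d_{\lambda+\mu}/d_\lambda$ for all $\mu\in P_+$.*

*Proof.* Put $v=v_{\lambda,\kappa}$, and define
$$y_{ab}=(e_\lambda^a\otimes1)(1\otimes v)e^b_{\lambda+\kappa},\qquad t_{ab}=\operatorname{Tr}(y_{ab}^*y_{ab})/d_{\lambda+\kappa}.$$
The lower bound on dimensions of summands gives $\|y_{ab}\|^2\le d_Xt_{ab}$.

If $V_{\lambda+\kappa+\mu'}\subset V_{\lambda+\mu}\otimes V_\kappa$, then $\mu-\mu'$ is a sum of positive roots. So $y_{ab}=0$ unless $b\le a$. The right partial trace of $vv^*$ is the scalar $d_{\lambda+\kappa}/d_\lambda$. Hence
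$$\sum_bt_{ab}=\frac{\operatorname{Tr}e^a_\lambda}{d_\lambda},\qquad\sum_at_{ab}=\frac{\operatorname{Tr}e^b_{\lambda+\kappa}}{d_{\lambda+\kappa}}.$$
It follows that
$$D(\lambda)-D(\lambda+\kappa)=\sum_{a>b}(a-b)\,t_{ab}.$$
This bounds every $y_{ab}$ with $a\ne b$. The morphism in the statement equals $\sum_{b\neq a}(y_{ab}-y_{ba})$, so the first claim follows.

For the second claim, take $X=V_\mu$, $\nu=\rho$ and $a=(\mu,\rho)$. Then $\sum_bt_{ba}=t_{aa}\le\sum_bt_{ab}$. ∎

By the second claim, $r(\mu)=\lim_{\lambda\to\infty}d_{\lambda+\mu}/d_\lambda$ exists and is positive for dominant $\mu$. It then exists for all $\mu\in P$, and $r:P\to(0,\infty)$ is a homomorphism. Decomposing $X\otimes V_\lambda$ and letting $\lambda\to\infty$, we obtain
$$d_X=\sum_\mu m_X(\mu)r(\mu),\qquad\inf D=\lim_{\lambda\to\infty}D(\lambda)=(b_X,\nu),$$
where $b_X=\sum_\mu m_X(\mu)r(\mu)\mu$.

The next lemma shows that the infimum is also approached along the ray through $\nu$, which may lie in a wall.

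**Lemma 4.2.** *$D(n\nu)\to\inf D$ as $n\to\infty$.*

*Proof.* We may assume that $X$ is simple. We have $d_{n\rho}^{1/n}\to r(\rho)$. Also $d_{n\rho}\ge r(\rho-\alpha_j)^n$, because $n(\rho-\alpha_j)$ is a weight of $V_{n\rho}$. Hence $r(\alpha_j)\ge1$ for all $j$.

Give the weights $\mu=n\nu-\sum k_j\alpha_j$ of $V_{n\nu}$ the probabilities $m_{V_{n\nu}}(\mu)r(\mu)/d_{n\nu}$. All $k_j$ are $O(n)$.

If $r(\alpha_j)>1$, then the probability that $k_j\ge\sqrt n$ tends to zero, because classical dimensions grow polynomially. If $r(\alpha_j)=1$, then $b_X$ is fixed by the reflection in $\alpha_j$, so $(b_X,\alpha_j)=0$. Therefore
$$\frac{(b_X,b_{V_{n\nu}})}{n\,d_{n\nu}}\longrightarrow(b_X,\nu).$$

Now work in the classical representation $X\otimes V_{n\nu}$ of $G$. Let $r$ act on weight spaces by the scalars $r(\mu)$. Its trace on the irreducible representation with highest weight $\eta$ is $d_\eta$. The split Casimir element of $\mathfrak g\otimes\mathfrak g$ acts on a summand with highest weight $n\nu+\mu$ by $n(\mu,\nu)+O(1)$.

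Compute the trace of this element multiplied by $r\otimes r$ in two ways: using weight spaces, where root vectors contribute nothing, and using irreducible summands. The result is
$$(b_X,b_{V_{n\nu}})=d_{n\nu}\big(nD(n\nu)+O(1)\big).$$
The lemma follows. ∎

### 4.2. A weight functor

Define $\omega:P_+^3\to\mathbb T$ by
$$(v_{\lambda,\mu}\otimes1)v_{\lambda+\mu,\kappa}=\omega(\lambda,\mu,\kappa)(1\otimes v_{\mu,\kappa})v_{\lambda,\mu+\kappa}.$$
It is a 3-cocycle on the monoid $P_+$. Since $\mathbb Z[P]$ is a localization of $\mathbb Z[P_+]$, we have
$$H^3(P_+;\mathbb T)=H^3(P;\mathbb T)=\operatorname{Hom}(\wedge^3P,\mathbb T).$$
After changing the phases of the $v_{\lambda,\kappa}$, we may therefore assume that
$$\omega(\lambda,\mu,\kappa)=\prod_{j<k<l}a_{jkl}^{\lambda(j)\mu(k)\kappa(l)}\tag{4.1}$$
with $a_{jkl}\in\mathbb T$. This formula defines a tricharacter on all of $P$.

**Proposition 4.3.** *There is a $*$-functor $\mathcal F$ from $\mathcal C$ to $P$-graded Hilbert spaces with $\dim\mathcal F(X)_\mu=m_X(\mu)$. There are natural graded unitaries $\mathcal F(X)\otimes\mathcal F(Y)\to\mathcal F(X\otimes Y)$, written $x\otimes y\mapsto xy$, such that*
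$$(xy)z=\omega(\mu,\mu',\mu'')\,x(yz)\tag{4.2}$$
*for vectors of weights $\mu,\mu',\mu''$.*

*Let $\xi_\lambda\in\mathcal F(V_\lambda)_\lambda$ be a unit vector. Given $\nu\in P_+$, let $p^a$ be the projection of $\mathcal F(X)$ onto its part of degree $a$. Then for all $x\in\mathcal F(X)$,*
$$\big\|\mathcal F(e^a_{n\nu})(x\xi_{n\nu})-(p^ax)\xi_{n\nu}\big\|\longrightarrow0.\tag{4.3}$$

*Proof.* Fix $\kappa\in P_+$. Consider the two isometries
$$I_1f=(f\otimes1)v_{\lambda+\mu,\kappa},\qquad I_2g=(1\otimes v_{\lambda,\kappa})g.$$
They map $H_\lambda(X,\mu)$ and $H_{\lambda+\kappa}(X,\mu)$, respectively, into $\operatorname{Hom}(V_{\lambda+\mu+\kappa},X\otimes V_\lambda\otimes V_\kappa)$.

Take $\nu=\rho$ and $a=(\mu,\rho)$. If $\mu'$ has degree $a$ and $V_{\lambda+\mu+\kappa}\subset V_{\lambda+\mu'}\otimes V_\kappa$, then $\mu'=\mu$. So $I_1I_1^*$ is composition with $e_\lambda^a\otimes1$. Lemma 4.1 now gives $\|I_1I_1^*I_2-I_2\|\to0$ as $\lambda\to\infty$.

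For large $\lambda$, both domains have dimension $m_X(\mu)$. Hence $S_\kappa=I_2^*I_1$ is asymptotically unitary, and
$$(f\otimes1)v_{\lambda+\mu,\kappa}=(1\otimes v_{\lambda,\kappa})S_\kappa f+o(\|f\|).\tag{4.4}$$

Fix a free ultrafilter on $\mathbb N$. For $\gamma\in P$, let $\mathbf H_\gamma(X,\mu)$ be the ultraproduct of the spaces $H_{m\rho+\gamma}(X,\mu)$ over $m$. It has dimension $m_X(\mu)$, and $S_\kappa:\mathbf H_\gamma\to\mathbf H_{\gamma+\kappa}$ is unitary. On these spaces,
$$S_{\kappa'}S_\kappa=\omega(\mu,\kappa,\kappa')S_{\kappa+\kappa'},\qquad S_\kappa\big((1\otimes g)f\big)=(1\otimes S_\kappa g)S_\kappa f.\tag{4.5}$$
The second identity follows by applying (4.4) to $f$ and then to $g$. For the first, evaluate
$$(f\otimes1\otimes1)(v_{\lambda+\mu,\kappa}\otimes1)v_{\lambda+\mu+\kappa,\kappa'}$$
in two ways: by applying (4.4) twice, and by rebracketing and applying it once. The resulting scalar is $\omega(\lambda+\mu,\kappa,\kappa')/\omega(\lambda,\kappa,\kappa')$.

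Let $\mathcal F(X)_\mu$ be the space of families $x=(x_\gamma)_{\gamma\in P}$, with $x_\gamma\in\mathbf H_\gamma(X,\mu)$, such that
$$S_\kappa x_\gamma=\omega(\mu,\gamma,\kappa)\,x_{\gamma+\kappa}\qquad(\gamma\in P,\ \kappa\in P_+).$$
By the first identity in (4.5), the unitaries $\omega(\mu,\gamma,\kappa)^{-1}S_\kappa$ form a directed system. So evaluation at any $\gamma$ identifies $\mathcal F(X)_\mu$ with $\mathbf H_\gamma(X,\mu)$. A morphism $\phi$ acts by composition with $\phi\otimes1$.

For $x,y$ of weights $\mu,\mu'$, put
$$(xy)_\gamma=\omega(\mu,\mu',\gamma)\,(1\otimes y_\gamma)\,x_{\gamma+\mu'}.$$
The second identity in (4.5) shows that $xy\in\mathcal F(X\otimes Y)_{\mu+\mu'}$. Decomposing $Y\otimes V_\lambda$ into simple objects shows that $x\otimes y\mapsto xy$ is unitary. Evaluation at $\gamma=0$ gives (4.2).

Finally, $(\xi_\lambda)_0$ is represented by $(v_{\lambda,m\rho})_m$, up to a phase. Apply Lemma 4.1 with $\lambda=n\nu$ and $\kappa=m\rho$. For homogeneous $x$, it bounds the square of the norm in (4.3) by $C(D(n\nu)-\inf D)\|x\|^2$. This tends to zero by Lemma 4.2. ∎

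### 4.3. Categories of semisimple rank one

Fix $i$, and take $\nu=\rho-\varpi_i$. Put $P^i=\{\chi\in P:\chi(i)=0\}$.

Let $\mathcal L(X,Y)$ be the span of all maps $\mathcal F(X)\to\mathcal F(Y)$ that are composites of maps $\mathcal F(f)$ and maps $1\otimes p^a$. These spaces are closed under adjoints. They are also closed under tensor products, because
$$p^a\otimes1=\sum_bp^{a+b}(1\otimes p^b).$$
Adding the ranges of projections as objects, we get a semisimple C\*-tensor category $\mathcal L$ of graded Hilbert spaces. It is rigid, since subobjects of dualizable objects are dualizable.

Let $U_\lambda\subset\mathcal F(V_\lambda)$ be the part of top degree $(\lambda,\nu)$. It is an object of $\mathcal L$. Its weights are $\lambda-k\alpha_i$ for $0\le k\le\lambda(i)$, each with multiplicity one. For dominant $\chi\in P^i$, counting dimensions shows that $\mathcal F(v_{\lambda,\chi})$ and $\mathcal F(v_{\chi,\lambda})$ give isomorphisms
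$$U_\lambda\otimes U_\chi\cong U_{\lambda+\chi}\cong U_\chi\otimes U_\lambda.\tag{4.6}$$
These $U_\chi$ are one dimensional, hence invertible. Taking products with their inverses gives one-dimensional objects $g_\chi$ of weight $\chi$, for all $\chi\in P^i$. They satisfy $g_\chi\otimes g_{\chi'}\cong g_{\chi+\chi'}$.

**Lemma 4.4.** *The simple objects of $\mathcal L$ are the $U_{k\varpi_i}\otimes g_\chi$, for $k\ge0$ and $\chi\in P^i$. In particular, an object of $\mathcal L$ is determined up to isomorphism by its weight multiplicities.*

*Proof.* For every $\phi\in\mathcal L(X,Y)$ there is a bounded sequence $f_n\in\operatorname{Hom}(X\otimes V_{n\nu},Y\otimes V_{n\nu})$ such that
$$\|\mathcal F(f_n)(x\xi_{n\nu})-(\phi x)\xi_{n\nu}\|\to0\quad\text{for all }x.$$
Indeed, (4.3) gives this for the generators, and the property passes to sums and composites.

Take $X=Y=V_\lambda$. By (4.6), $U_\lambda\xi_{n\nu}$ lies in the summand $\mathcal F(V_{\lambda+n\nu})$, on which $f_n$ acts as a scalar. Hence $\phi$ is scalar on $U_\lambda$. So $U_\lambda$ is simple.

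Conversely, a simple object $W\subset\mathcal F(X)$ lies in a single degree $a$. By (4.3), $\mathcal F(e_{n\nu}^a)$ is nonzero on $W\otimes U_{n\nu}$ for large $n$. Comparing degrees shows that the image lies in a sum of objects $U_\eta$. So $W\otimes U_{n\nu}\cong U_\eta$ for some $\eta$, and (4.6) completes the list. The formal characters of the listed objects are linearly independent, which gives the last claim. ∎

Put $U=U_{\varpi_i}$. It has an orthonormal basis $u_1,u_2$ of weights $\mu_1=\varpi_i$ and $\mu_2=\varpi_i-\alpha_i$. Put $\delta=\mu_1+\mu_2\in P^i$, and fix unit vectors $\epsilon_\chi\in g_\chi$.

By Lemma 4.4, $U\otimes U\cong U_{2\varpi_i}\oplus g_\delta$. So $\mathcal L$ contains unitaries $\phi_\chi$ and a nonzero morphism $t$, unique up to scalars, of the form
$$\phi_\chi:g_\chi\otimes U\to U\otimes g_\chi,\qquad\epsilon_\chi u_k\mapsto\psi_k(\chi)\,u_k\epsilon_\chi,$$
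$$t:g_\delta\to U\otimes U,\qquad\epsilon_\delta\mapsto u_1u_2-z\,u_2u_1\quad(z\ne0).$$
Both coefficients of $t$ are nonzero because the corresponding morphism $\bar U\otimes g_\delta\to U$ is onto, as $U$ is simple. Put $\psi=\psi_1/\psi_2:P^i\to\mathbb T$.

**Lemma 4.5.** $\omega=1$.

*Proof.* Put
$$\beta_\mu(\chi,\chi')=\frac{\omega(\mu,\chi,\chi')\,\omega(\chi,\chi',\mu)}{\omega(\chi,\mu,\chi')},\qquad A(\mu,\chi,\chi')=\frac{\beta_\mu(\chi,\chi')}{\beta_\mu(\chi',\chi)}.$$
Then $A$ is the alternation of $\omega$, and $A(\varpi_j,\varpi_k,\varpi_l)=a_{jkl}$ for $j<k<l$.

Let $\chi,\chi'\in P^i$. By (4.2), the morphism $(\phi_\chi\otimes1)(1\otimes\phi_{\chi'})$ acts by
$$(\epsilon_\chi\epsilon_{\chi'})u_k\mapsto\psi_k(\chi)\psi_k(\chi')\beta_{\mu_k}(\chi,\chi')\,u_k(\epsilon_\chi\epsilon_{\chi'}).$$
It is proportional to $\phi_{\chi+\chi'}$, so
$$\psi(\chi+\chi')=\psi(\chi)\psi(\chi')\beta_{\alpha_i}(\chi,\chi').\tag{4.7}$$
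Exchanging $\chi$ and $\chi'$ gives $A(\alpha_i,\chi,\chi')=1$.

Similarly, $(1\otimes\phi_\chi)(\phi_\chi\otimes1)$ acts by
$$\epsilon_\chi(u_ku_l)\mapsto\psi_k(\chi)\psi_l(\chi)\beta_\chi(\mu_k,\mu_l)^{-1}(u_ku_l)\epsilon_\chi.$$
It must map the range of $1\otimes t$ to the range of $t\otimes1$. Hence $A(\chi,\mu_1,\mu_2)=1$, which is equivalent to $A(\alpha_i,\varpi_i,\chi)=1$.

Since $P=P^i\oplus\mathbb Z\varpi_i$, we conclude that $A(\alpha_i,\cdot,\cdot)=1$. This holds for every $i$, so $A$ descends to $P/Q$. That group is generated by at most two elements, so $A=1$. By (4.1), $\omega=1$. ∎

### 4.4. Generators and relations

Thus $\mathcal F$ is a unitary fiber functor. By Tannaka–Krein duality [Wo], $\mathcal C\simeq\operatorname{Rep}\mathbb G$ for a compact quantum group $\mathbb G$.

Let $\mathcal U=\prod_\lambda B(\mathcal F(V_\lambda))$ be the algebra of natural endomorphisms of $\mathcal F$, not required to preserve the grading. Let $\Delta$ be its coproduct. Functions on $P$ define elements of $\mathcal U$.

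**Lemma 4.6.** *For each $i$ there are $Y_i\in\mathcal U$ of weight $-\alpha_i$, a homomorphism $K_i:P\to\mathbb C^\times$, and $q_i>0$, such that*
$$\Delta(Y_i)=Y_i\otimes1+K_i\otimes Y_i,\qquad\|Y_i\xi_{\varpi_i}\|=1,$$
$$|K_i(\lambda)|=q_i^{\lambda(i)},\qquad K_i(\alpha_i)=q_i^2.$$

*Proof.* We keep the notation of §4.3. By (4.7), $\psi$ is a character of $P^i$. The morphism $(1\otimes t^*)(t\otimes1)$ sends $\epsilon_\delta u_1$ to $-\bar z\,u_1\epsilon_\delta$, and $\epsilon_\delta u_2$ to $-z\,u_2\epsilon_\delta$. Hence $\psi(\delta)=\bar z/z$.

Define $K_i$ by $K_i|_{P^i}=\psi$ and $K_i(\mu_1)=\bar z$. Then $K_i(\mu_2)=1/z$, and the assertions about $K_i$ hold with $q_i=|z|$.

Put $Y_iu_1=u_2$, $Y_iu_2=0$ and $Y_i\epsilon_\chi=0$. Extend $Y_i$ to tensor words in $U$ and the $g_\chi$ by the stated coproduct rule. It commutes with the unitaries $g_\chi\otimes g_{\chi'}\to g_{\chi+\chi'}$. It commutes with $\phi_\chi$ because $K_i(\chi)\psi_2(\chi)=\psi_1(\chi)$. It commutes with $t$ and $t^*$ because
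$$Y_it\epsilon_\delta=(1-zK_i(\mu_2))\,u_2u_2=0,\qquad t^*Y_i(u_1u_1)=(K_i(\mu_1)-\bar z)\,\epsilon_\delta=0.$$
So $Y_i$ commutes with all morphisms in the C\*-tensor subcategory $\mathcal L_0$ that these morphisms generate.

We claim that $\mathcal L_0$, completed under sums and subobjects, is a full subcategory of $\mathcal L$. Let $W_k\subset U^{\otimes k}$ be the joint kernel of the maps $1\otimes t^*\otimes1$. In $\mathcal L_0$, its orthogonal complement is a summand of a multiple of $U^{\otimes(k-2)}\otimes g_\delta$.

A vector in $W_k$ is determined by its coefficients on the ordered monomials $u_1^lu_2^{k-l}$. So $\dim W_k\le k+1$. Since $u_1^k\in W_k$, Lemma 4.4 gives $W_k\cong U_{k\varpi_i}$ in $\mathcal L$. By induction, every word decomposes within $\mathcal L_0$ into objects $W_k\otimes g_\chi$. These are simple and pairwise nonisomorphic in $\mathcal L$, which proves the claim.

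Every simple object of $\mathcal L$ occurs in a word. Hence $Y_i$ extends naturally to all of $\mathcal L$, with the same coproduct rule. Restricting it to the objects $\mathcal F(X)$ gives the required element of $\mathcal U$. ∎

**Lemma 4.7.** *Let $Y_i,K_i,q_i$ have the properties stated in Lemma 4.6, and put $q_{ij}=K_i(\alpha_j)$. Then $q_{ji}=\bar q_{ij}$, and*
$$Y_i^*Y_j-\bar q_{ij}^{\,-1}Y_jY_i^*=\delta_{ij}h_i,\qquad h_i(\lambda)=\frac{q_i^{2\lambda(i)}-1}{q_i^2-1}.$$
*Here $h_i(\lambda)=\lambda(i)$ if $q_i=1$.*

*Proof.* Let $J=Y_i^*Y_j-\bar q_{ij}^{\,-1}Y_jY_i^*-\delta_{ij}h_i$. Expanding the coproduct gives
$$\Delta(J)=J\otimes1+K_i^*K_j\otimes J+(q_{ji}^{-1}-\bar q_{ij}^{\,-1})\,K_jY_i^*\otimes Y_j.\tag{4.8}$$

Both $J$ and $J^*$ annihilate every $\xi_\lambda$. For $i\ne j$, this holds because $\lambda\pm(\alpha_i-\alpha_j)$ are not weights of $V_\lambda$. For $i=j$, the last term of (4.8) vanishes, and $J=J^*$ annihilates each $\xi_{\varpi_k}$. It then annihilates their products, and so every $\xi_\lambda$.

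Let $\xi_\lambda^*$ be the functional defined by $\xi_\lambda$. Since $\xi_\lambda^*J=0$ and $\xi_\lambda^*Y_j=0$, formula (4.8) gives
$$(1\otimes\xi_\lambda^*)\Delta(J)=J(1\otimes\xi_\lambda^*).$$

Take $x\in\mathcal F(X)_\mu$, and use $\nu=\rho$ and $a=(\mu,\rho)$. The vector $w_n=\mathcal F(e^a_{n\rho})(x\xi_{n\rho})$ is a sum of highest weight vectors, as one sees by comparing degrees. So $\Delta(J)w_n=0$. By (4.3),
$$0=J(1\otimes\xi_{n\rho}^*)w_n\longrightarrow Jx.$$
Thus $J=0$. Now (4.8) gives $q_{ji}=\bar q_{ij}$. ∎

*Proof of Theorem C.* The identities $|q_{ij}|=|q_{ji}|$ and the connectedness of the Dynkin diagram give $q>0$ with $q_i=q^{(\alpha_i,\alpha_i)/2}$ for all $i$. Hence $K_i=\tau_ik_i$, where $k_i(\lambda)=q^{(\lambda,\alpha_i)}$ and $\tau_i$ is a unitary character of $P$. Moreover $\tau_i(\alpha_i)=1$ and $\tau_i(\alpha_j)\tau_j(\alpha_i)=1$.

By exponentiating a real alternating form on $P\otimes\mathbb R$, choose an alternating unitary bicharacter $b$ on $P$ with $b(\alpha_i,\alpha_j)^2=\tau_i(\alpha_j)^{-1}$. Change the tensor structure of $\mathcal F$ by this 2-cocycle, so that $\Delta$ becomes $b\Delta(\cdot)b^{-1}$.

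Put $b_i=b(\alpha_i,\cdot)$. The elements $Y_ib_i$ and $K_ib_i^2$ have the properties in Lemma 4.6 for the new coproduct. So we may assume that every $\tau_i$ is trivial on $Q$.

Put $E_i=q_i^{1/2}Y_i^*$ and $F_i=q_i^{1/2}Y_ik_i^{-1}$. Lemma 4.7 now gives
$$[E_i,F_j]=\delta_{ij}\frac{k_i-k_i^{-1}}{q_i-q_i^{-1}},\qquad E_i^*=F_ik_i,$$
with the usual interpretation at $q=1$. These are relations of the compact form of $U_q(\mathfrak g)$.

Together with the weights, these relations determine all inner products of the vectors $F_{i_1}\cdots F_{i_l}\xi_\lambda$. The span of these vectors is therefore unitarily isomorphic to the irreducible $U_q(\mathfrak g)$-module with highest weight $\lambda$. By dimension, the span is all of $\mathcal F(V_\lambda)$. This identifies $\mathcal U$ with the corresponding $*$-algebra of $G_q$, whose coproduct satisfies $\Delta_q(Y_i)=Y_i\otimes1+k_i\otimes Y_i$.

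Choose representatives for $P/Q$. Write each $\mu\in P$ as $\mu_0+\sum n_i(\mu)\alpha_i$, with $\mu_0$ a representative. Put
$$c(\lambda,\mu)=\prod_i\tau_i(\lambda)^{-n_i(\mu)}.$$
Then $\partial c$ descends to $P/Q$, and
$$c\,\Delta_q(Y_i)\,c^{-1}=Y_i\otimes1+\tau_ik_i\otimes Y_i=\Delta(Y_i).$$
The $Y_i$, their adjoints and the functions on $P$ generate the image of $\mathcal U$ in each $B(\mathcal F(X))$. Hence $\Delta=c\Delta_q(\cdot)c^{-1}$, and $\mathcal C\simeq\operatorname{Rep}G_q^c$. ∎

## 5. Proof of Theorem D

Let $\mathbb G$ be of $G$-type. By Theorem C, $\operatorname{Rep}\mathbb G\simeq\operatorname{Rep}G_q^c$. Kac type means that quantum and classical dimensions agree, and this happens exactly when $q=1$.

**The case $q\ne1$.** Neshveyev and Yamashita proved that every dimension-preserving unitary fiber functor on $\operatorname{Rep}G_q^c$ factors through the maximal torus [NY1, NY2]. Such a functor is thus given by a 2-cocycle $c'$ on $P$. Hence $\mathbb G\cong G_q^{c'c}$.

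**The case $q=1$.** Let $\mathcal O(\mathbb G)=\bigoplus_\lambda\mathcal O(\mathbb G)_\lambda$ be the Hopf $*$-algebra of matrix coefficients. The irreducible representations of $\tilde G$ are the pairs $(\lambda,k)\in P_+\times\mathbb Z^e$ whose entries have the same image in $P/Q$. Summing over these pairs, define a quantum group $\tilde{\mathbb G}$ by
$$\mathcal O(\tilde{\mathbb G})=\bigoplus_{(\lambda,k)}\mathcal O(\mathbb G)_\lambda\otimes t^k\subset\mathcal O(\mathbb G)\otimes\mathbb C[\mathbb Z^e].$$

Its representation category is $\operatorname{Rep}\tilde G$, twisted by the pullback of $\partial c$ to $\mathbb Z^e$. Since $e\le2$, we have $H^3(\mathbb Z^e;\mathbb T)=0$. Hence $\tilde{\mathbb G}\cong\tilde G_\Omega$ for a unitary dual 2-cocycle $\Omega$. The group-like elements of $\mathcal O(\tilde{\mathbb G})$ are central, and setting them equal to $1$ recovers $\mathcal O(\mathbb G)$.

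Conversely, suppose that the group-like elements of $\mathcal O(\tilde G_\Omega)$ are central. For fixed $\lambda$, they permute the coefficient spaces of the representations $(\lambda,k)$ simply transitively. So setting them equal to $1$ gives a Kac quantum group $\mathbb G$ of $G$-type. The map sending a coefficient $x$ of $(\lambda,k)$ to $[x]\otimes t^k$ identifies $\tilde G_\Omega$ with $\tilde{\mathbb G}$.

**Centrality is equivalent to admissibility.** Let $M$ be the full multiplicity algebra of $\Omega$. By [BDV], its core is spanned by the entries of unitary matrices $X^V$, for $V\in\operatorname{Irr}\tilde G$, and these entries are linearly independent. They satisfy $\alpha_g(X^V)=X^VV(g)$. The quantum group $\tilde G_\Omega$ acts on the core by
$$X^V_{ij}\mapsto\sum_kV^\Omega_{ik}\otimes X^V_{kj},$$
where $V^\Omega$ is the representation corresponding to $V$.

For a character $\chi$, put $w=X^\chi$. By ergodicity, $wX^Vw^*=C_VX^V$ for a unitary matrix $C_V$ with complex entries. Applying the action of $\tilde G_\Omega$ gives
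$$\chi^\Omega\,V^\Omega\,(\chi^\Omega)^{-1}=C_VV^\Omega C_V^{-1}.$$
So the group-like element $\chi^\Omega$ is central if and only if every $C_V$ is a scalar. Such scalars form a monoidal automorphism of the identity functor of $\operatorname{Rep}\tilde G$, that is, an element $z\in Z(\tilde G)$. Hence $\chi^\Omega$ is central if and only if $\operatorname{Ad}w=\alpha_z$ for some central $z$.

Now write $M=\operatorname{Ind}_H^{\tilde G}\pi(\Lambda)'$, as in Theorem B. Then $w$ is the function $g\mapsto\overline{\chi(g)}w_0$, where $w_0\in\pi(\Lambda)'$ is a unitary with
$$\pi(l)w_0\pi(l)^*=\chi(\theta(l))\,w_0\qquad(l\in L).$$
This unitary is unique up to a scalar.

The equality $\operatorname{Ad}w=\alpha_z$ holds if and only if $z\in H$ and $w_0$ implements the action of $z$ on $\pi(\Lambda)'$. By the description $L=L_M$ in Section 3, applied to the factor $\pi(\Lambda)'$, this says that $(z,[w_0])\in L$. Requiring this for every $\chi$ is exactly admissibility.

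**Isomorphisms.** An isomorphism $\mathbb G\cong\mathbb G'$ induces an automorphism of the fusion rules of $G$. By [Mc], this comes from a diagram automorphism. It acts on $P/Q$ by $\pm1$ if $e=1$, and by an element of $GL_2(\mathbb F_2)$ if $e=2$. In both cases this action lifts to $GL_e(\mathbb Z)$. So $\tilde{\mathbb G}\cong\tilde{\mathbb G}'$.

The converse holds because isomorphisms preserve group-like elements. By Tannaka–Krein duality, $\tilde G_\Omega\cong\tilde G_{\Omega'}$ if and only if the two fiber functors differ by a unitary monoidal autoequivalence of $\operatorname{Rep}\tilde G$. For a compact connected group $K$, the group of such autoequivalences is $H^2(\widehat{Z(K)};\mathbb T)\rtimes\operatorname{Out}(K)$ [NT2]. Here $Z(\tilde G)=\mathbb T^e$.

**Simplicity and property $F$.** Hopf $*$-subalgebras of $\mathcal O(\mathbb G)$ are determined by the fusion rules. So they correspond to the closed normal subgroups of $G$, namely $G$ itself and the subgroups $C\subset Z(G)$.

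For such $C$, the map $u^\lambda_{ij}\mapsto\delta_{ij}\,\lambda|_C$ makes $C$ a normal quantum subgroup of $\mathbb G$. Its quotient is the corresponding subalgebra. Thus every Hopf $*$-subalgebra comes from a normal quantum subgroup, which is property $F$.

By [W1, Lemma 3.3], a normal quantum subgroup is determined by its quotient. Hence the groups $C$ are the only proper normal quantum subgroups of $\mathbb G$. The fusion rules also show that $\mathbb G$ is a connected compact matrix quantum group with no nontrivial one-dimensional representations. So $\mathbb G$ is simple in the sense of [W2]. ∎
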